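\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[letterpaper]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Wmod}{\cW_\kappa\operatorname{-mod}^\heartsuit}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
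\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Wild ramification for $\mathscr{W}$-algebras]{A Levelt--Turrittin theorem and the wild linkage principle for $\mathscr{W}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cW_\kappa$ be the principal affine $\cW$-algebra of a simple Lie algebra, at any level. We prove a quantum version of the formal classification of meromorphic connections. The abelian category of all smooth $\cW_\kappa$ modules is stratified by the shapes of irregular types. At noncritical level, each stratum consists of $D$-modules on a space of irregular types, with coefficients in tame twisted modules for the $\cW$-algebra of a Levi subalgebra.

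As applications, we embed every simple smooth module in a twisted free field module with tame coefficients, and extend the linkage principle and the classification of Verma embeddings to wild ramification. The main tool is a Weyl group invariant form of the Miura map.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Hukuhara, Turrittin and Levelt reduces the study of connections on the punctured formal disc to the regular singular case. After passing to a ramified cover, any connection is the sum of a polar part $Q$, valued in a Cartan subalgebra, and a regular singular connection for the centralizer of $Q$; see \cite{BV} for general groups.

The category of smooth modules for the principal $\cW$-algebra is a quantum counterpart of the moduli of such connections. At the critical level, its objects are sheaves on the space of opers on the punctured disc. At every level, Raskin identified its derived category with the Whittaker model of Kac--Moody representations \cite{R}. This gives it a central place in the local quantum geometric Langlands program.

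What is known about its structure mostly concerns the analogue of regular singularities, namely Category $\OO$. There Arakawa computed the simple characters \cite{A07}, and Dhillon determined the blocks and the homomorphisms between Verma modules \cite{Dh}. The remaining modules are wildly ramified. They are needed to generate the category on which Dhillon's semi-infinite cohomology is defined, and they occur in gauge theory as irregular states \cite{GT}, \cite{KMST}. For the Virasoro algebra, Mazorchuk and Zhao reduced the simple ones to modules over finite dimensional solvable Lie algebras \cite{MZ}. We know of no comparable theory in higher rank.

There are two obstacles. The modes of a $\cW$-algebra do not span a Lie algebra, so one cannot induce from a subalgebra. Moreover, the free field realization is not invariant under the Weyl group. Thus a twisted Fock module, which ought to model a ramified polar part, is in general not a module for the $\cW$-algebra at all.

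In this paper we overcome both obstacles, and prove the analogue of the Levelt--Turrittin theorem for every simple Lie algebra and every level.

\section{Statement of Results}\label{sres}

Let $\fg$ be a simple complex Lie algebra, with Cartan subalgebra $\h$, roots $R$, simple roots $\Pi$ and Weyl group $W$. We identify $\h$ with $\h^*$. For $I\subset\Pi$, write $R_I$ and $W_I$ for the corresponding root system and Weyl group, $\h_I$ for the span of $I$, and $\fz_I$ for its orthogonal complement. Set $N_I=\{g\in W: gI=I\}$.

Fix a level $\kappa$, and let $\kappa_c$ be the critical level. Write $\Wmod$ for the abelian category of all smooth modules for $\cW_\kappa$; no grading or finiteness is assumed. The $\cW$-algebra of the Levi subalgebra attached to $I$ is a tensor product $\pi_{\fz_I}\otimes\cW_I$, where $\pi_{\fz_I}$ is a Heisenberg vertex algebra and $\cW_I$ is the $\cW$-algebra of the semisimple part. The group $N_I$ acts on both factors. We call a module, possibly twisted, \emph{tame} if each vector is killed by all sufficiently long products of modes that lower the conformal weight.

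\subsection{Irregular types}
An \emph{irregular type} is a finite sum
$$Q=\sum_{n\in\Q^{>0}}x_nz^{-n},\qquad x_n\in\h,$$
such that some $w\in W$ satisfies $wx_n=e^{2\pi in}x_n$ for all $n$. For a root $\alpha$, let $r_\alpha$ be the order of the pole of $\alpha(Q)$, with $r_\alpha=0$ if $\alpha(Q)=0$.

After conjugating $Q$ by $W$, we may and do assume that each subsystem $\{\alpha: r_\alpha\leqslant r\}$ is generated by simple roots. In particular, $\{\alpha:r_\alpha=0\}=R_I$ for some $I$, and there is a unique choice of $w$ in $N_I$. We call $\tau=(I,w,(r_\alpha))$ the \emph{shape} of $Q$. Shapes of conjugate irregular types are called conjugate.

The irregular types of shape $\tau$ form the complement $E_\tau$ of finitely many hyperplanes in a finite dimensional vector space. The finite group
$$\Gamma_\tau=\{g\in N_I:\ gw=wg,\ r_{g\alpha}=r_\alpha \text{ for all }\alpha\}$$
acts freely on it.

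\subsection{The formal structure of smooth modules}
The positive modes of a $w$-twisted Heisenberg field commute, and should be regarded as the coefficients of $Q$. For a root $\alpha$, write $\alpha_n$ for the modes of its projection to $\fz_I$.

\begin{defn}
The category $\cK_\tau$ consists of the $\Gamma_\tau$-equivariant, $w$-twisted modules for $\pi_{\fz_I}\otimes\cW_I$ such that
\begin{enumerate}
\item the action of $\cW_I$ is tame, and
\item for every $\alpha\notin R_I$, the modes $\alpha_n$ with $n>r_\alpha$ act locally nilpotently, and $\alpha_{r_\alpha}$ acts invertibly.
\end{enumerate}
\end{defn}

If $\kappa\neq\kappa_c$, the nonzero Heisenberg modes generate a Weyl algebra. By Kashiwara's lemma, an object of $\cK_\tau$ is then the same as a $\Gamma_\tau$-equivariant $D$-module on $E_\tau$ with two commuting actions: one of the zero modes $\C[\fz_I^w]$, and a tame $w$-twisted one of $\cW_I$. Our main result is that $\Wmod$ is assembled from these categories.

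\begin{theo}\label{main}
For any $\fg$ and $\kappa$, there is a filtration
$$0=\cC^{(0)}\subset\cC^{(1)}\subset\cC^{(2)}\subset\cdots\subset\Wmod$$
by Serre subcategories closed under direct sums, with the following properties.
\begin{enumerate}
\item Every module is the union of its submodules that lie in some $\cC^{(n)}$.
\item The quotients $\cC^{(n)}/\cC^{(n-1)}$ are equivalent to the categories $\cK_\tau$, with each conjugacy class of shapes occurring once.
\item The right adjoint of the quotient functor $\cC^{(n)}\to\cK_\tau$ is exact and fully faithful. It sends $X$ to a module with underlying vector space $X^{\Gamma_\tau}$.
\end{enumerate}
\end{theo}

The construction involves some choices, made in Proposition \ref{symm}, which we fix once and for all.

\begin{cor}\label{simples}
Every simple smooth $\cW_\kappa$ module is the unique simple submodule of $X^{\Gamma_\tau}$, for a simple object $X$ of some $\cK_\tau$. The conjugacy class of $\tau$, and the isomorphism class of $X$, are determined by the module.
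\end{cor}

\begin{ex}
Let $\fg=\mathfrak{sl}_2$ and $\kappa\ne\kappa_c$. The nonzero shapes are indexed by $r\in\frac12\Z^{>0}$. One has $w=(-1)^{2r}$, $\Gamma_\tau=\{\pm1\}$ and $\dim E_\tau=\lceil r\rceil$, and there is a zero mode exactly when $r\in\Z$. Thus $\cK_\tau$ is governed by an algebra of Gelfand--Kirillov dimension $2r+1$. This is the dimension of the solvable Lie algebra spanned by $L_0,\dots,L_{2r}$ in \cite{MZ}.
\end{ex}

\subsection{The linkage principle with wild ramification}
The cleanest statement results from fixing the irregular type. Let $Q$ have shape $\tau$, and let $N$ be a tame $w$-twisted module for $\pi_{\fz_I}\otimes\cW_I$. Adding $Q(z)/z$ to the Heisenberg field and inducing from the trivial group to $\Gamma_\tau$ gives an object of $\cK_\tau$. By Theorem \ref{main}, we obtain a $\cW_\kappa$ module $N^Q$, with the same underlying vector space as $N$.

\begin{theo}\label{wild}
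The functor $N\mapsto N^Q$ is exact and fully faithful. Its essential image $\cT_Q$ is closed under subquotients and extensions in $\Wmod$. If $Q$ and $Q'$ are not conjugate, then $\Hom$ and $\Ext^1$ vanish between objects of $\cT_Q$ and $\cT_{Q'}$.
\end{theo}

So the submodule structure of a wild module in $\cT_Q$ is exactly that of a tame module for a Levi subalgebra. To make this explicit, say that $Q$ has \emph{trivial holonomy} if any power of $w$ that preserves a connected component of $I$ fixes it pointwise. This holds for every $Q$ in type $A$. In any type, it holds if $Q$ is unramified or if $I$ is empty.

\begin{cor}\label{link}
Suppose that $\kappa\neq\kappa_c$ and that $Q$ has trivial holonomy. Let $I_1,\dots,I_s$ represent the $w$-orbits of connected components of $I$. Then $\cT_Q$ is equivalent to the category of tame untwisted modules for $\cW_{I_1}\otimes\cdots\otimes\cW_{I_s}$ with a commuting action of $\C[\fz_I^w]$.

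Let $M_Q(\lambda)$ correspond to $\C_{\lambda_0}\otimes M(\lambda_1)\otimes\cdots\otimes M(\lambda_s)$, where $\lambda_0\in\fz_I^w$ and the $M(\lambda_j)$ are Verma modules. Let $L_Q(\lambda)$ be its simple quotient. Then:
\begin{enumerate}
\item $[M_Q(\lambda):L_Q(\mu)]=\delta_{\lambda_0,\mu_0}\prod_j[M(\lambda_j):L(\mu_j)]$.
\item $\Hom(M_Q(\mu),M_Q(\lambda))$ has dimension at most one, and nonzero maps are injective. It is nonzero if and only if $\lambda_0=\mu_0$ and $M(\mu_j)$ embeds in $M(\lambda_j)$ for every $j$.
\end{enumerate}
\end{cor}

The multiplicities in (1) are values of Kazhdan--Lusztig polynomials by \cite{A07}. The linkage classes and the embeddings in (2) are described by double cosets in integral Weyl groups and their Bruhat order \cite[\S2.2]{Dh}.

Our last statement concerns modules defined directly by generators and relations. Let $u_i$ be the free generators of $\cW_\kappa$, with weights $d_i$ and modes $u_{i,n}$, and let their symbols be the basic invariants $P_i$.

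\begin{cor}\label{whit}
Let $\kappa\neq\kappa_c$ and $r\in\Q^{>0}$. Choose scalars $c_{i,n}$ for the integers $n$ with $r(d_i-1)\leqslant n\leqslant rd_i$. Suppose there is a regular $x\in\h$ with $P_i(x)=c_{i,rd_i}$ when $rd_i\in\Z$, and $P_i(x)=0$ otherwise. Then the universal module generated by a vector $v$ with
$$u_{i,n}v=c_{i,n}v\quad(r(d_i-1)\leqslant n\leqslant rd_i),\qquad u_{i,n}v=0\quad(n>rd_i)$$
is nonzero and simple.
\end{cor}

For the Virasoro algebra this is known, cf. \cite{LGZ}, \cite{MZ}.

\subsection{Relation to earlier work}
The filtration by slope is implicit in Raskin's generalized vacuum modules \cite{R}. It is parallel to the slope of opers \cite{CK}, and to the depth of categorical representations of loop groups \cite{Y}. The spaces $E_\tau$ are the deformation spaces of irregular types studied in \cite{BDR}. Descent along a chain of twisted Levi subgroups is familiar from Yu's construction of supercuspidal representations \cite{Yu}.

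Our method also has antecedents. Comparing an algebra with that of a Levi subalgebra after completion goes back, in other settings, to Bezrukavnikov--Etingof \cite{BE} and Losev \cite{L}. Localization of vertex algebras by means of differential operators is due to \cite{MSV} and \cite{AKM}. The invariant Miura map of Section \ref{smiura} is modeled on the passage to the odd part of a WKB solution \cite{KT}.

\subsection{Future directions}
Theorem \ref{main} describes the strata of the abelian category. We do not determine how they are glued, and we do not claim that every simple object of $\cK_\tau$ comes from a simple module. For objects supported at a single irregular type, Theorem \ref{wild} shows that this is the case.

When the holonomy is nontrivial, Theorem \ref{wild} leads to tame modules twisted by diagram automorphisms, whose linkage we do not study here. It would also be interesting to extend our results to derived categories, and to compare them with the duality of \cite{Dh}.

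\subsection{Organization of the Paper}
Section \ref{sprel} fixes notation. In Section \ref{sslope}, we define the slope and the leading term of a module. In Section \ref{smiura}, we construct the invariant Miura map. In Section \ref{sstep}, we use it to remove the leading term of a module, and in Section \ref{sproofs} we iterate to obtain the results above.

\section{Preliminaries}\label{sprel}

\subsection{The Miura map}
For an affine space $S$, write $\C[S_\infty]$ for the ring of differential polynomials on $S$. Let $\pi_\h$ be the Heisenberg vertex algebra attached to the form $\kappa-\kappa_c$ on $\h$, and define $\pi_{\mathfrak a}$ similarly for a subspace $\mathfrak a$. We identify $\pi_\h$ with $\C[\h_\infty]$.

It is graded by conformal \emph{weight}, and filtered by polynomial \emph{degree}. The weight of a monomial is its degree plus its number of derivatives. If $a$ and $b$ have degrees at most $\delta$ and $\delta'$, then Wick's theorem gives
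\begin{equation}\label{deg}
\deg a_{(n)}b\leqslant\delta+\delta'\quad(n\in\Z),\qquad \deg a_{(n)}b\leqslant\delta+\delta'-1\quad(n\geqslant0).
\end{equation}
Subalgebras carry the induced filtration.

For $J\subset\Pi$, let $\cW_J$ be the principal $\cW$-algebra of the semisimple Lie algebra with simple roots $J$. Its level is the one whose shift from the critical level is the restriction of $\kappa-\kappa_c$. Thus $\cW_\Pi=\cW_\kappa$. We use the following standard facts; see \cite[Ch.~15]{FBZ}, \cite{A17} and \cite{G}.

\begin{theo}\label{miura}
At every level, the Miura map embeds $\cW_J$ in $\pi_{\h_J}$ as a graded subalgebra. Moreover:
\begin{enumerate}
\item $\cW_J$ is freely generated by elements $u_i$ of weight $d_i$, whose symbols are basic invariants $P_i$ of $W_J$, of degree $d_i$. In particular, $\gr\cW_J=\C[(\h_J/W_J)_\infty]$.
\item If $I\subset J$, then $\cW_J\subset\pi_{\fz_I\cap\h_J}\otimes\cW_I$.
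\item The action of $N_J$ on $\pi_{\h_J}$ preserves $\cW_J$.
\end{enumerate}
\end{theo}

At generic level, (2) and (3) follow from the description of $\cW_J$ as the joint kernel of the screening operators indexed by $J$. They persist at all levels because, by (1), each weight space varies as a subbundle.

We choose the span of the $u_i$ to be stable under $N_J$. Send a monomial in $\C[(\h_J/W_J)_\infty]$ to the average, over all orderings, of the corresponding creation modes applied to the vacuum. This gives an $N_J$-equivariant linear isomorphism with $\cW_J$, which we call \emph{symmetrization}.

\subsection{Twisted modules}
Let $V$ be a graded vertex algebra with an automorphism $\sigma$ of finite order. For $a$ of weight $\Delta$, we write
$$Y(a,z)=\sum_n a_{(n)}z^{-n-1}=\sum_n a_nz^{-n-\Delta}$$
for its field on a $\sigma$-twisted module. If $a$ is an eigenvector of $\sigma$, then $a_n$ occurs only when $\sigma a=e^{-2\pi in}a$. Modules are smooth, i.e. each vector is killed by $a_n$ for $n\gg0$. Apart from $Y(1,z)=\operatorname{id}$, the only axiom is the Borcherds identity
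\begin{multline}\label{borch}
\sum_{j\geqslant0}\binom mj(a_{(p+j)}b)_{(m+n-j)}\\
=\sum_{j\geqslant0}(-1)^j\binom pj\big(a_{(m+p-j)}b_{(n+j)}-(-1)^pb_{(n+p-j)}a_{(m+j)}\big).
\end{multline}
Here $p\in\Z$, the elements $a,b$ are eigenvectors, and $m,n$ lie in the allowed cosets of $\Z$.

If a group of automorphisms commutes with $\sigma$, an \emph{equivariant} module is one with an action of the group such that $ga_ng^{-1}=(ga)_n$.

\section{Slopes and leading terms}\label{sslope}

In this section, $V$ is either $\cW_J$ or a product $\pi_{\mathfrak a}\otimes\cW_I$, and $\sigma$ is an automorphism induced by an element of $W$ as above. We have $\gr V=\C[S_\infty]$ for a graded affine space $S$. We take the generators $u_i$ to be eigenvectors of $\sigma$. All modules are $\sigma$-twisted.

\subsection{The slope filtration}
A \emph{word} is a product of modes $u_{i,n}$. Its \emph{mode number} is the sum of the $n$, and its \emph{degree} is the sum of the $d_i$.

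\begin{lemma}\label{reorder}
The following hold on any given vector of a module.
\begin{enumerate}
\item If $a$ has degree at most $\delta$, then $a_n$ acts as a finite combination of words of mode number $n$ and degree at most $\delta$. The terms of degree $\delta$ are obtained by substituting the fields $u_i(z)$ into the symbol of $a$.
\item Two words that differ only in the order of their factors differ by a combination of words with the same mode number and smaller degree.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $p=-1$ of \eqref{borch} expresses the modes of $a_{(-1)}b$ as normally ordered sums, up to modes of the $a_{(j)}b$ with $j\geqslant0$. The case $p=0$ expresses commutators through the same elements. Both claims follow from \eqref{deg} by induction on the degree.
\end{proof}

Fix a rational number $r\geqslant0$. The \emph{valuation} of a word with mode number $n$ and degree $\delta$ is $n-r\delta$. Valuations lie in $\frac1e\Z$ for some positive integer $e$. We call $u_{i,n}$ \emph{positive}, \emph{leading} or \emph{negative} according to the sign of $n-rd_i$. By Lemma \ref{reorder}, reordering a word produces errors whose valuation is larger by at least $r$.

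For a module $M$, let $F^aM$ consist of the vectors killed by all words of valuation greater than $-a$. Then $F^aM=0$ for $a>0$, and a word of valuation $v$ maps $F^aM$ to $F^{a+v}M$. We say that $M$ has \emph{slope at most $r$} if it is the union of the $F^aM$. Let $\cC_r$ be the category of such modules.

\begin{lemma}\label{slope}
A vector $m$ lies in some $F^aM$ if and only if all sufficiently long products of positive modes kill it. It lies in $F^0M$ if and only if all positive modes kill it.
\end{lemma}

\begin{proof}
Necessity is clear. For the converse, smoothness shows that only finitely many products of positive modes of a given length are nonzero on $m$. So there is $N\geqslant0$ such that all products of positive modes with valuation greater than $N$ kill $m$. In the second case we may take $N=0$.

Given a word of valuation greater than $N$, move its positive modes to the right. The resulting word kills $m$. The errors have smaller degree and no smaller valuation, so they kill $m$ by induction.
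\end{proof}

It follows that $\cC_r$ is a Serre subcategory closed under direct sums, and that $\cC_0$ consists of the tame modules. Every module is the union of its submodules of bounded slope. As $r$ grows, $\cC_r$ changes only at the discrete set of $r$ for which there is a leading mode. For $r>0$, we write $r^-$ for a number in $[0,r)$ whose positive modes are the positive and leading modes for $r$.

\subsection{Support and localization}
Now let $r>0$. For $M$ in $\cC_r$, the modes $u_{i,n}$ act on $\gr_FM$ by commuting operators. The leading modes generate the ring $B$ of functions on
$$S^r=\{s\in S:\ \sigma s=e^{2\pi ir}\cdot s\},$$
where the dot denotes the action of $\C^\times$ given by the grading. For $b\in B$, we write $\mathbf b$ for any lift to a combination of words in the leading modes.

Let $Y\subset S^r$ be closed, with ideal generated by $g_1,\dots,g_l$. We say that $M$ is \emph{supported on $Y$} if this ideal acts locally nilpotently on $\gr_FM$.

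By descending induction along the filtration, this is equivalent to asking that each vector be killed by all sufficiently long products of the $\bfg_j$ and the positive modes. For the same reason, it may be tested on any exhaustive filtration that is compatible with valuations and vanishes in large degrees. So the modules supported on $Y$ form a Serre subcategory $\cC_r(Y)$, closed under direct sums, and $\cC_r(\{0\})=\cC_{r^-}$.

\begin{lemma}\label{loc}
Let $f\in B$. For $M$ in $\cC_r(Y)$, the localization $M[\bff^{-1}]$ is naturally in $\cC_r(Y)$. If $\bff$ is bijective on $M$, then $\bff^{-1}$ preserves each $F^aM$.
\end{lemma}

\begin{proof}
For a mode $c$ and $k\geqslant0$, we have
\begin{equation}\label{ore}
c\,\bff^k=\sum_{j\geqslant0}\binom kj\bff^{k-j}(-\ad\bff)^j(c).
\end{equation}
Each application of $\ad\bff$ raises the valuation by at least $r$. So on a given vector the sum is finite, and we may use it to define the action on $\bff^km$ for all $k\in\Z$.

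Apply an instance of \eqref{borch} to $\bff^km$, and multiply by $\bff^{-k}$. The number of contributing terms is bounded independently of $k$, and both sides are polynomial in $k$. They agree for $k\geqslant0$, hence for all $k$. The same reasoning shows that the action is well defined.

Finally, \eqref{ore} shows that the subspaces $(F^aM)[\bff^{-1}]$ form a filtration compatible with valuations. Its associated graded is $(\gr_FM)[f^{-1}]$. The remaining claims follow.
\end{proof}

Set $Z=Y\cap\{f\neq0\}$. Let $\cC_r(Z)$ be the full subcategory of $\cC_r(Y)$ on which $\bff$ is bijective. Equivalently, $f$ is bijective on $\gr_F$, so the choice of lift is immaterial. Localization is exact and is left adjoint to the inclusion. Therefore
\begin{equation}\label{quot}
\cC_r(Y)/\cC_r(Y\setminus Z)\simeq\cC_r(Z).
\end{equation}

\subsection{The order filtration}
We next refine the valuation, so that the associated graded sees only the normal directions to $Z$. Fix a rational $\epsilon>0$ with $\epsilon<1/e$ and $2\epsilon<r$. Consider the following \emph{letters}, each with an \emph{order}:
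\begin{itemize}
\item the modes $u_{i,n}$ of valuation $v\neq0$, of order $v+\epsilon$;
\item the operators $\bfg_j$, of order $\epsilon$;
\item the leading modes and $\bff^{-1}$, of order $0$.
\end{itemize}
Let $\cA$ be the algebra they generate. For a vector $m$ in an object of $\cC_r(Z)$, let $G^am\subset\cA m$ be the span of the products of letters of total order at least $a$, applied to $m$.

Write $\mathscr I$ for the ideal of $Z$ in $B[f^{-1}]$, and set
$$\cG=\operatorname{Sym}_{\OO(Z)}(\mathscr I/\mathscr I^2)\otimes\C[u_{i,n}: n\neq rd_i].$$
We grade this algebra by order.

\begin{lemma}\label{order}
Let $N>0$ be such that $m$ is killed by every product of letters of positive order whose total order is at least $N$. Such an $N$ exists. Then $G^Nm=0$, and $\gr_G(\cA m)$ is a quotient of $\cG/\cG\cdot\cG_{\geqslant N}$.
\end{lemma}

\begin{proof}
The number $N$ exists because $m$ is smooth and supported on $Y$. The order of a product of letters is at least its valuation, and the order of a single letter exceeds its valuation by at most $\epsilon$. Hence interchanging two adjacent letters produces errors whose valuation is larger by at least $r$, and whose order is larger by at least $r-2\epsilon>0$. For $\bff^{-1}$, this uses $[\bff^{-1},c]=-\bff^{-1}[\bff,c]\bff^{-1}$.

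Take a product of order at least $N$, and move its letters of positive order to the right. The result kills $m$. The errors kill $m$ by descending induction on the valuation, since all products of large valuation do so by Lemma \ref{loc}. Thus $G^Nm=0$.

The letters commute on $\gr_G(\cA m)$. Those of order zero act through $B[f^{-1}]$, and hence through $\OO(Z)$, because the $\bfg_j$ have positive order. If $\sum b_jg_j\in\mathscr I^2$, then $\sum\mathbf b_j\bfg_j$ has order at least $\min(2\epsilon,r)>\epsilon$. So the $\bfg_j$ act through $\mathscr I/\mathscr I^2$. This gives an action of $\cG$, generated by the class of $m$, and $\cG_{\geqslant N}$ kills that class.
\end{proof}

\section{The invariant Miura map}\label{smiura}

Fix $I\subsetneq J\subset\Pi$ and a subgroup $\Sigma\subset N_J$. Set
$$\fz=\fz_I\cap\h_J,\qquad V'=\pi_\fz\otimes\cW_I,\qquad \widetilde\Gamma_I=\{g\in W_J\Sigma:gI=I\}.$$
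The group $\widetilde\Gamma_I$ acts on $V'$. It also acts on $\cW_J$, through the projection $g\mapsto\bar g$ from $W_J\Sigma$ to $\Sigma$. The inclusion $\Phi:\cW_J\to V'$ is not equivariant, but its symbol is. In this section, we correct $\Phi$ after completing $V'$.

Write $S=\h_J/W_J$ and $S'=\h_J/W_I=\fz\times\h_I/W_I$, and let $\mu:S'\to S$ be the projection. Let
$$f=\prod_{\alpha\in R_J\setminus R_I}\alpha|_\fz,\qquad D=\deg f,\qquad \fz^\circ=\{x\in\fz:f(x)\neq0\}.$$
The stabilizer in $W_J$ of a point of $\fz^\circ$ is $W_I$. Hence $\mu$ is \'etale along $\fz^\circ\times\{0\}$.

\subsection{Completion}
By symmetrization, we identify $\cW_J$ with $\C[S]\otimes\Lambda$ and $V'$ with $\C[S']\otimes\Lambda'$. Here $\Lambda$ and $\Lambda'$ are the polynomial rings in the proper derivatives of the coordinates. In either algebra, write
$$a_{(n)}b=\sum_{k\geqslant0}m_{n,k}(a,b),$$
where $m_{n,k}$ lowers the total degree by $k$. Similarly, write $\Phi=\sum_k\Phi_k$.

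\begin{lemma}\label{diffop}
For fixed monomials $\lambda,\lambda'$ in the derivatives, the map $(F,G)\mapsto m_{n,k}(F\lambda,G\lambda')$ is a bidifferential operator. The map $F\mapsto\Phi_k(F\lambda)$ is a differential operator along $\mu$.
\end{lemma}

\begin{proof}
We write the argument for $V=\cW_J$; it is the same for $V'$. Consider the Rees algebra $\bigoplus_\delta\hbar^\delta V_{\leqslant\delta}$ of the degree filtration. It is identified with $\C[S_\infty][\hbar]$, with products $\sum_k\hbar^km_{n,k}$.

Fix a point $s\in S$ with coordinates $s_i$, and let $\mathfrak m_s\subset\C[S_\infty]$ be the ideal of the constant jet at $s$. Give height one to each mode of the fields $\hbar^{d_i}u_i(z)-s_i$, and height two to $\hbar$. Let $H^p$ be the span of the products of height at least $p$, applied to the vacuum.

The commutator of two modes is divisible by $\hbar$, so reordering does not lower the height. Therefore $H^p=\sum_k\hbar^k\mathfrak m_s^{p-2k}$. The modes of a normally ordered monomial of height $p$ are sums of products of height at least $p$. Hence $H^p{}_{(n)}H^q\subset H^{p+q}$, i.e.
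$$m_{n,k}(\mathfrak m_s^p,\mathfrak m_s^q)\subset\mathfrak m_s^{p+q-2k}.$$

The number of derivatives in $m_{n,k}(F\lambda,G\lambda')$ is determined by $n,k,\lambda,\lambda'$. So the value at $s$ of each of its finitely many coefficients depends only on the jets of $F$ and $G$ at $s$, to an order independent of $s$. This is the first claim.

For the second, let $s'\in S'$. The map $\Phi$ sends the shifted generators at $\mu(s')$ into $H^1$ at $s'$. It therefore preserves all the $H^p$, and we conclude in the same way.
\end{proof}

Let $\mathscr R$ be the graded completion of $\C[S']$ along $\fz^\circ\times\{0\}$, so that
$$\mathscr R_d=\prod_{j\geqslant0}\C[\fz][f^{-1}]_{d-j}\otimes\C[\h_I/W_I]_j.$$
Define $\cV=\bigoplus_{\Delta\in\Z}\cV_\Delta$ by
$$\cV_\Delta=\prod_\lambda\mathscr R_{\Delta-\operatorname{wt}\lambda}\,\lambda,$$
where $\lambda$ runs over the monomials of $\Lambda'$. Each $\cV_\Delta$ is complete for the degree filtration.

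By Lemma \ref{diffop}, the products of $V'$ extend to $\cV$. Indeed, only finitely many triples $(k,\lambda,\lambda')$ contribute to the terms with a given number of derivatives. The action of $\widetilde\Gamma_I$ extends as well; we denote it by $\rho_0$. A \emph{homomorphism} will mean a linear map that preserves the weight, the vacuum and all products.

\subsection{Making the Miura map invariant}

\begin{pro}\label{symm}
There is a homomorphism $\phi:\cW_J\to\cV$ such that
\begin{enumerate}
\item $\phi-\Phi$ strictly lowers the degree, and
\item $\rho_0(g)\phi(a)=\phi(\bar ga)$ for all $g\in\widetilde\Gamma_I$ and $a\in\cW_J$.
\end{enumerate}
\end{pro}

\begin{proof}
The Jacobian of $\mu$ is a unit in $\mathscr R$. So the derivations $\partial/\partial P_i$ of $\C[S]$ extend to $\mathscr R$, and a polydifferential operator on $\mathscr R$ is determined by its restriction to $\C[S]$.

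Define $\cV^\natural$ as we defined $\cV$, but with $\Lambda$ in place of $\Lambda'$. By Lemma \ref{diffop}, the products of $\cW_J$ extend to $\cV^\natural$, and $\Phi$ extends to a map $\widehat\Phi:\cV^\natural\to\cV$. It is a homomorphism, since this is an identity of bidifferential operators that holds on $\C[S]$. Its symbol is the isomorphism of jet rings induced by the \'etale map $\mu$. So $\widehat\Phi$ is bijective.

Let $\widetilde\Gamma_I$ act on $\cV^\natural$ through its action on $\mathscr R$ and the action of $\Sigma$ on $\Lambda$. This action preserves the products, because it does so on $\cW_J$. Transport it along $\widehat\Phi$ to an action $\rho_1$ on $\cV$. Then $\rho_1(g)\Phi(a)=\Phi(\bar ga)$, and $\rho_1$ agrees with $\rho_0$ on $\gr\cV$.

It remains to conjugate $\rho_1$ to $\rho_0$. Suppose that $\rho_1(g)\rho_0(g)^{-1}-1$ lowers the degree by at least $k\geqslant1$, for all $g$. Then
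$$\xi_g=\log\big(\rho_1(g)\rho_0(g)^{-1}\big)$$
is a derivation of $\cV$. Modulo operators that lower the degree by $k+1$, we have
$$\xi_{gg'}\equiv\xi_g+\rho_0(g)\xi_{g'}\rho_0(g)^{-1}.$$
Let $\xi$ be the average of the $\xi_g$. Averaging the congruence over $g'$ gives $\xi_g\equiv\xi-\rho_0(g)\xi\rho_0(g)^{-1}$. Thus $e^{-\xi}\rho_1e^{\xi}$ agrees with $\rho_0$ to one more order.

By completeness, we obtain an automorphism $U$ of $\cV$, trivial on $\gr\cV$, with $U\rho_1U^{-1}=\rho_0$. Take $\phi=U\circ\Phi$.
\end{proof}

\subsection{Action on modules}\label{action}
Fix $r>0$ and $w\in\widetilde\Gamma_I$. Set
$$\overline E=\{x\in\fz:wx=e^{2\pi ir}x\},\qquad E=\overline E\cap\fz^\circ,$$
and assume that $E$ is nonempty. As $f$ is invariant under $w$, we have $rD\in\Z$.

Let $\cD_{I,w}$ be the category $\cC_r(E\times\{0\})$ of $w$-twisted $V'$ modules. Explicitly, $\cW_I$ acts with slope at most $r^-$, the Heisenberg modes $a_n$ with $n>r$ act locally nilpotently, and $\bff'=f(a_r)$ is bijective. The modes $a_r$ commute, so $\OO(E)$ acts on every object of $\cD_{I,w}$.

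\begin{pro}\label{act}
For $X$ in $\cD_{I,w}$, the modes $b_n$ extend naturally from $b\in V'$ to $b\in\cV$, and \eqref{borch} continues to hold. If $b$ has degree at most $\delta$, then $b_n$ acts on each vector as a finite combination of products of words and powers of $\bff'^{-1}$, of valuation at least $n-r\delta$.
\end{pro}

\begin{proof}
Let $b=b'\otimes b''$ be a monomial in $\pi_\fz\otimes\cW_I$, and fix $x\in X$. We first define the modes of $f^kb$ for all $k\in\Z$.

Recall the twisted Wick formula \cite[\S9.2]{FLM}. To form $Y(b',z)$, one applies to $b'$ the exponential of a certain second order differential operator with constant coefficients, substitutes the Heisenberg field $a(z)$, and normally orders. Apply this to $f^kb'$, and take the Taylor expansion of $f^k$ about the term $a_rz^{-r-1}$ of $a(z)$.

This writes $(f^kb)_{n+krD}$ as a sum of terms indexed by a set that does not depend on $k$. Each term is a polynomial in $k$, times a normally ordered product of modes and one factor $\bff'^{\,k-j}$. If $\delta$ is the degree of $b$, its valuation is $n-r\delta$ plus $2r$ for each use of the second order operator.

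Only finitely many terms act nontrivially on $x$, uniformly in $k$. Indeed, the valuation of such a term is bounded above, as is the total valuation of its positive modes. This bounds the number of its nonleading modes, and also $j$. So the formula makes sense for all $k\in\Z$, and by \eqref{ore} the vector
$$\bff'^{-k}(f^kb)_{n+krD}\,x$$
depends polynomially on $k$. The identity $f^{k}b=f^{k-1}(fb)$ is respected, since it is respected for $k\geqslant1$.

We next pass to infinite sums. Suppose $b$ has weight $\Delta$, and degree $\delta'$ in the Heisenberg variables. Use the slope $r$ for $\pi_\fz$ and the slope $r^-$ for $\cW_I$ to define valuations. Then $b_n$ has valuation at least
\begin{equation}\label{tail}
n-r\Delta+(r-r^-)(\Delta-\delta').
\end{equation}
In an element of $\cV_\Delta$, we have $\delta'\to-\infty$ along the terms. So all but finitely many of them kill $x$, and $b_n$ is defined for all $b\in\cV$. The stated bound on valuations holds by construction.

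Finally, consider \eqref{borch} for a pair $f^kb$, $f^lc$, with mode numbers shifted by $krD$ and $lrD$. Apply it to $x$ and multiply by $\bff'^{-k-l}$. By \eqref{tail}, the number of contributing terms is bounded independently of $(k,l)$. By Lemma \ref{diffop}, \eqref{ore} and the preceding discussion, each of them is polynomial in $(k,l)$. The identity holds for $k,l\geqslant0$, hence always. It passes to infinite sums by \eqref{tail}, since products do not increase the total Heisenberg degree.
\end{proof}

By Propositions \ref{symm} and \ref{act}, pulling back along $\phi$ makes every object of $\cD_{I,w}$ a $\bar w$-twisted $\cW_J$ module.

\section{Removing the leading term}\label{sstep}

We now fix a \emph{datum} $(J,\Sigma,\sigma)$, consisting of $J\subset\Pi$, a subgroup $\Sigma\subset N_J$ and a central element $\sigma\in\Sigma$. We also fix $r>0$. The notation $S^r$ and $\cC_r$ refers to $\sigma$-twisted $\cW_J$ modules.

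\subsection{The strata of leading terms}
Let $Y_D\subset S^r$ be the closed subset on which at most $D$ roots of $R_J$ are nonzero. Thus $Y_0=\{0\}$. For $D>0$, let $f_D$ be the $D$-th elementary symmetric function of the roots. It cuts out $Y_{D-1}$ in $Y_D$. Set $Z=Y_D\setminus Y_{D-1}$, with its reduced structure.

A point of $Z$ lifts to some $x\in\fz^\circ$, for a subset $I$ with $|R_J\setminus R_I|=D$. There is a unique $w\in W_J\sigma\cap\widetilde\Gamma_I$ with $wx=e^{2\pi ir}x$. So $x$ lies in the variety $E$ of Subsection \ref{action}.

Let $\widetilde\Gamma$ be the centralizer of $w$ in $\widetilde\Gamma_I$, and set $\Gamma=\widetilde\Gamma\cap W_J$. The group $\Gamma$ acts freely on $E$. Two points of $E$ are conjugate under $W_J$ exactly when they are conjugate under $\Gamma$.

Let $\cG$ be the algebra of Lemma \ref{order} for $(\cW_J,Z)$, and let $\cG'$ be that for $(V',E\times\{0\})$. We use the same $\epsilon$ for both.

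\begin{lemma}\label{geom}
We have $Z=\bigsqcup E/\Gamma$, where the union runs over the $W_J$-conjugacy classes of pairs $(I,w)$ as above. The differential of $\mu$ gives an isomorphism $\OO(E)\otimes_{\OO(Z)}\cG\simeq\cG'$ of graded algebras.
\end{lemma}

\begin{proof}
The map $\mu$ is \'etale along $\fz^\circ\times\{0\}$, and it intertwines the automorphisms $e^{-2\pi ir}w$ and $e^{-2\pi ir}\sigma$. So the induced map of fixed loci $S'^r\to S^r$ is \'etale along $E\times\{0\}$.

Near this locus, the $D$ roots outside $R_I$ are nonzero. Hence the preimage of $Z$ there is $E\times\{0\}$. It follows that $E\to Z$ is \'etale and identifies the conormal modules. The images for distinct classes are disjoint and open, which gives the first claim.

For $v\neq0$, the modes of valuation $v$ span an eigenspace of the above automorphism on the cotangent space at a fixed point. These eigenspaces are also identified by $d\mu$.
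\end{proof}

We will need objects of $\cD_{I,w}$ for which Lemma \ref{order} is sharp. Write $\cA'$ and $G'$ for the algebra of letters and the order filtration attached to $V'$.

\begin{pro}\label{free}
For each $N>0$, there is a $\widetilde\Gamma$-equivariant object $P=\cA'p$ of $\cD_{I,w}$, with $p$ invariant, such that $\gr_{G'}P=\cG'/\cG'\cdot\cG'_{\geqslant N}$ and $G'^Np=0$.
\end{pro}

\begin{proof}
Here the letters $\bfg_j$ are simply the leading modes of $\cW_I$. Choose an integer $T\geqslant r+N$. Let $\mathbb F$ be the universal $w$-twisted $\pi_{\h_J}$ module generated by a vector $p$ with $a_np=0$ for $n>T$.

For the degree filtration, $\gr\mathbb F$ is the ring of functions on the space of series $\sum_{n\leqslant T}x_nz^{-n-1}$ with $wx_n=e^{2\pi in}x_n$. Let $u'_i$ be the generators of $V'$, of weights $d_i'$. The modes $u'_{i,n}$ with $n>Td'_i$ kill $p$.

The symbols of the remaining modes are algebraically independent. To see this, let $\rho_I$ be half the sum of the positive roots in $R_I$. It is fixed by $w$ and regular for $W_I$, so the differentials of these symbols are linearly independent at the series $\rho_Iz^{-T-1}$.

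Order these modes linearly, with those of positive order on the right. By Lemma \ref{reorder}, the ordered words applied to $p$ form a basis of the $V'$-submodule $\mathbb M$ generated by $p$. Moreover, any word applied to $p$ is a combination of ordered words with no larger degree and no smaller order.

Let $K\subset\mathbb M$ be the span of the ordered words whose letters of positive order have total order at least $N$. We claim that $K$ is a submodule. It suffices to show that $ctp\in K$, for any word $c$ and any word $t$ of order at least $N$ in letters of positive order.

We use induction on the degree of $ct$. Modulo smaller degree, we may assume that $c=c_-c_+$ is ordered, where $c_+$ collects the letters of positive order. Then $c_+tp$ is a combination of ordered words of order at least $N$. The term of top degree involves only letters of positive order, so $c_-$ carries it into $K$. To the other terms, the inductive hypothesis applies. This proves the claim.

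Thus $K$ is the submodule generated by the words of order at least $N$. In particular, it is stable under $\widetilde\Gamma$. The quotient $\mathbb M/K$ has a basis of ordered words, and its associated graded is the polynomial ring in the modes modulo the ideal generated in orders at least $N$. The omitted modes cause no trouble, since they have order at least $N$.

Take $P=(\mathbb M/K)[\bff'^{-1}]$. By \eqref{ore}, its associated graded is the localization at $f$.
\end{proof}

\subsection{The equivalence}
Write $\cD_{I,w}^\Gamma$ for the category of $\Gamma$-equivariant objects. By Proposition \ref{symm}, the action of $\cW_J$ on such an object commutes with $\Gamma$.

\begin{theo}\label{step}
Taking invariants defines an equivalence
$$\Theta:\prod_{(I,w)}\cD_{I,w}^\Gamma\longrightarrow\cC_r(Z),\qquad \Theta(X)=\bigoplus_{(I,w)}X_{I,w}^\Gamma,$$
where $(I,w)$ runs over the same classes as in Lemma \ref{geom}.
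\end{theo}

\begin{proof}
We treat the factors together, so that $\cG'$ now denotes the product of the corresponding algebras. By Lemma \ref{geom}, its ring of invariants is $\cG$.

We first compute the action of $\cW_J$ on $\gr_{G'}(\cA'x)$, for a vector $x$ in $X$. Let $y$ denote the coordinates on $S'$, and write $y_v$ for their modes of valuation $v$. Let $u_{i,n}$ have valuation $v$. By Lemma \ref{reorder} and Propositions \ref{symm} and \ref{act}, it acts as the corresponding coefficient of $(\mu^*P_i)(y(z))$, up to terms of valuation at least $v+r$.

Expand this coefficient about the leading modes $y_0$. Modulo terms of order at least $v+2\epsilon$, we find that $u_{i,n}$ acts as
$$(\mu^*P_i)(y_0)\quad\text{if }v=0,\qquad\qquad \sum_j\frac{\partial\mu^*P_i}{\partial y_j}(y_0)\,y_{j,v}\quad\text{if }v\neq0.$$
Consequently, each letter for $\cW_J$ shifts $G'$ by at least its order, and acts on the associated graded through the map $\cG\to\cG'$ of Lemma \ref{geom}. In particular, the lift of $f_D$ acts there by the unit $f$, and so is bijective. This shows that $\Theta$ takes values in $\cC_r(Z)$.

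The functor $\Theta$ is exact. As $\Gamma$ acts freely on $E$, Galois descent gives
\begin{equation}\label{galois}
X=\OO(E)\cdot X^\Gamma.
\end{equation}
So $\Theta$ is also conservative.

Next, let $x\in\Theta(X)$. By Lemma \ref{order}, $\gr_{G'}(\cA'x)$ is a quotient of $\cG'$. Its invariants are therefore a quotient of $\cG$, so that $\gr_G(\cA x)$ surjects onto them. The filtrations are discrete and vanish in large degrees. Hence
\begin{equation}\label{dense}
G^ax=\Theta(G'^ax)\quad\text{for all }a,\qquad\text{and}\qquad \cA x=\Theta(\cA'x).
\end{equation}
It follows that every subobject of $\Theta(X)$ in $\cC_r(Z)$ has the form $\Theta(X_1)$, for a unique subobject $X_1$ of $X$. Applying this to the graph of a morphism shows that $\Theta$ is fully faithful.

For essential surjectivity, let $M$ be in $\cC_r(Z)$ and let $m\in M$. Choose $N>0$ with $G^Nm=0$, and let $(P,p)$ be as in Proposition \ref{free}, in every factor. Consider the vector $q=(m,p)$ in $M\oplus\Theta(P)$. It satisfies $G^Nq=0$, so we have maps
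$$\cG/\cG\cdot\cG_{\geqslant N}\twoheadrightarrow\gr_G(\cA q)\longrightarrow\gr_{G'}\Theta(P).$$
Their composite is an isomorphism, by Lemma \ref{geom} and Proposition \ref{free}. So the projection $\cA q\to\Theta(P)$ is an isomorphism. In other words, $\cA q$ is the graph of a map $\Theta(P)\to M$ that sends $p$ to $m$.

Thus $M$ is a quotient of $\Theta(X)$, for a direct sum $X$ of such objects $P$. The kernel has the form $\Theta(X_1)$, and so $M\simeq\Theta(X/X_1)$.
\end{proof}

To iterate, we must keep track of $\Sigma$ and of the center of the Levi. Write $\cC(J,\Sigma,\sigma)$ for the category of $\Sigma$-equivariant, $\sigma$-twisted modules for $\pi_{\fz_J}\otimes\cW_J$. Note that $(I,\widetilde\Gamma,w)$ is again a datum, and that $\fz_I=\fz_J\oplus\fz$.

\begin{cor}\label{stepeq}
The full subcategory of $\cC(J,\Sigma,\sigma)$ whose objects lie in $\cC_r(Z)$ is equivalent to a finite product, indexed by the $W_J\Sigma$-conjugacy classes of pairs $(I,w)$. The factor at $(I,w)$ is the full subcategory of $\cC(I,\widetilde\Gamma,w)$ whose objects lie in $\cD_{I,w}$.

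The equivalence sends $X$ to the induction of $X^\Gamma$ from $\widetilde\Gamma/\Gamma$ to $\Sigma$. It preserves local nilpotence and invertibility of polynomials in the positive modes of $\pi_{\fz_J}$.
\end{cor}

\begin{proof}
By Theorem \ref{step}, the category $\cC_r(Z)$ is a product over the pieces $E/\Gamma$ of $Z$. These are permuted by $\Sigma$. So an equivariant object is determined by its part over one piece in each orbit, together with the action of the stabilizer of that piece.

This stabilizer is $\widetilde\Gamma/\Gamma$. Indeed, suppose $s\in\Sigma$ preserves the piece, and let $x\in E$. We can find $g\in W_Js$ with $gI=I$ and $gx\in E$. Then $gwg^{-1}$ lies in $W_J\sigma\cap\widetilde\Gamma_I$ and scales $gx$ by $e^{2\pi ir}$, so it equals $w$.

The map $\phi$ is equivariant and $\Theta$ is fully faithful. Hence an action of $\widetilde\Gamma/\Gamma$ on $X^\Gamma$ is the same as an extension of the action of $\Gamma$ on $X$ to $\widetilde\Gamma$. Likewise, the modes of $\pi_{\fz_J}$ are endomorphisms of $X^\Gamma$, and so extend uniquely to $X$, with the same relations. By \eqref{galois}, smoothness, local nilpotence and invertibility hold on $X$ if and only if they hold on $X^\Gamma$.
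\end{proof}

\section{Proofs of the main results}\label{sproofs}

\subsection{The stratification}

\begin{proof}[Proof of Theorem \ref{main}]
Start with the datum $(J_0,\Sigma_0,w_0)=(\Pi,1,1)$, whose category is $\Wmod$. Filter it by the subcategories $\cC_r(Y_D)$. There are finitely many of these below any given slope. They begin with the tame modules, and they exhaust every module by Lemma \ref{slope}.

By \eqref{quot} and Corollary \ref{stepeq}, each later quotient is a finite product of full subcategories of categories $\cC(J_1,\Sigma_1,w_1)$. Each of these is defined by a bound on the slope of $\cW_{J_1}$ and by conditions on the Heisenberg factor.

Filter each of them in the same way, using the action of $\cW_{J_1}$. This filtration is finite. Localization and passage to the maximal submodule with given support are functorial, so they respect the equivariant structure and the conditions on the Heisenberg factor. We may therefore apply \eqref{quot} and Corollary \ref{stepeq} again. We continue until the action of the $\cW$-algebra is tame.

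Taking preimages, we obtain a filtration of $\Wmod$ indexed by the natural numbers. Its quotients correspond to sequences
$$\Pi=J_0\supsetneq J_1\supsetneq\cdots\supsetneq J_s,\qquad r_1>\cdots>r_s>0,\qquad w_j\in W_{J_{j-1}}w_{j-1}\cap N_{J_j},$$
for which the varieties $E$ at each step are nonempty. The $j$-th step is taken up to conjugacy by $W_{J_{j-1}}\Sigma_{j-1}$. By induction, this group is the simultaneous stabilizer in $W$ of the earlier root systems $R_{J_i}$ and cosets $W_{J_i}w_i$. So each $W$-conjugacy class of sequences occurs once.

These sequences are the same as shapes. Given a sequence, put $I=J_s$, $w=w_s$, and $r_\alpha=r_j$ for $\alpha\in R_{J_{j-1}}\setminus R_{J_j}$. Choosing a point $x_j$ of $E$ at each step gives an irregular type $\sum_jx_jz^{-r_j}$ of this shape. Conversely, a shape determines the $J_j$ and $r_j$, and $w_j$ is the unique element of $W_{J_j}w\cap N_{J_j}$. The description of stabilizers above gives $\Sigma_s=\Gamma_\tau$.

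It remains to compare the conditions on the Heisenberg factor. Let $\fz^{(j)}=\fz_{J_j}\cap\h_{J_{j-1}}$. The $j$-th step requires that the modes of $\fz^{(j)}$ of index greater than $r_j$ be locally nilpotent, and that $f$ evaluated on its modes of index $r_j$ be invertible.

A root in $R_{J_{j-1}}\setminus R_{J_j}$ projects into $\bigoplus_{i\geqslant j}\fz^{(i)}$. Conversely, $\fz^{(j)}$ lies in the span of the projections of the roots in $R_{J_{j-1}}$. So, taken over all $j$, these conditions are those defining $\cK_\tau$. This proves (1) and (2).

At each step, the right adjoint of the quotient functor is the equivalence of Corollary \ref{stepeq} followed by an inclusion. It is exact and fully faithful, and it identifies the invariants under $\Sigma_j$ with the invariants under $\Sigma_{j-1}$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{simples}]
Let $M$ be simple, and let $n$ be minimal with $M$ in $\cC^{(n)}$. The image $X$ of $M$ in $\cK_\tau$ is simple, and the unit of adjunction embeds $M$ in $X^{\Gamma_\tau}$. By adjunction, $X^{\Gamma_\tau}$ has no nonzero submodule in $\cC^{(n-1)}$. Its quotient by $M$ does lie in $\cC^{(n-1)}$. So every nonzero submodule contains $M$.
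\end{proof}

\subsection{Modules with a fixed irregular type}

\begin{proof}[Proof of Theorem \ref{wild}]
The group $\Gamma_\tau$ acts freely on $E_\tau$. So shifting and inducing identifies the tame $w$-twisted modules with the objects of $\cK_\tau$ supported on the orbit of $Q$. The first claim now follows from Theorem \ref{main}.

For the others, we prove a statement for an arbitrary datum $(J,\Sigma,\sigma)$. The construction of $\cT_Q$ applies to $\cC(J,\Sigma,\sigma)$, for irregular types $Q$ with monodromy in $W_J\sigma$, taken up to $W_J\Sigma$. We claim that for finitely many distinct classes, the direct sums of objects of the $\cT_Q$ form a subcategory closed under subquotients and extensions, and that it is the product of the $\cT_Q$. This implies the theorem.

We use induction on $J$, and on the largest pole order $r$ of the components of the $Q$ in $\h_J$. If $r=0$, the objects in question are those which are tame over $\cW_J$, and on which the positive modes of $\pi_{\fz_J}$ act locally finitely with prescribed eigenvalues. The claim is then clear.

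Let $r>0$. All the modules under consideration, including subquotients and extensions, lie in $\cC_r$ and are supported on a finite subset of $S^r$. Choose $b\in B$ that separates its points. Then $\mathbf b$ acts locally finitely. Its generalized eigenspaces are submodules, because $\ad\mathbf b$ raises valuations. So every such module decomposes canonically according to the points of its support.

The part at the origin has smaller slope, and is covered by induction on $r$. On the part at any other point, the relevant $f_D$ acts invertibly, so this part lies in $\cC_r(Z)$. Corollary \ref{stepeq} carries the modules supported on the $\Sigma$-orbit of that point to the modules supported on its preimage in $E$. On both sides, these are closed under subquotients and extensions among all modules. We conclude by induction on $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{link}]
As $\kappa\neq\kappa_c$, a tame $w$-twisted $\pi_{\fz_I}$ module is induced from a module over its zero modes $\C[\fz_I^w]$.

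By the assumption on holonomy, $\cW_I$ is a tensor product of algebras $\cW_{I_j}^{\otimes m_j}$, on each of which $w$ acts by a cyclic permutation. Barron, Dong and Mason \cite{BDM} identify the twisted modules for such a tensor power with the untwisted modules for $\cW_{I_j}$. Their functor is a change of coordinate in the fields, on the same vector space. So it preserves tameness and commuting actions. Together with Theorem \ref{wild}, this gives the equivalence.

Multiplicities and spaces of singular vectors are multiplicative under external tensor products. Hence (1) follows. So does (2), given the theorem of \cite[\S2.2]{Dh} that at noncritical level, $\Hom$ between two Verma modules has dimension at most one and nonzero maps are injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{whit}]
The hypothesis says that the leading eigenvalues define a point of the regular stratum $Z\subset S^r$. We apply Theorem \ref{step} with $J=\Pi$, $\sigma=1$ and $I=\varnothing$. Here $Y_D=S^r$, so there are no letters $\bfg_j$.

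For $X$ in $\cD_{\varnothing,w}$, the commuting modes $a_n$ with $0\leqslant n\leqslant r$ act on $F^0X$. By the proof of Proposition \ref{act}, the mode $u_{i,n}$ with $r(d_i-1)\leqslant n\leqslant rd_i$ acts there as the corresponding coefficient of
$$P_i\Big(\sum_{0\leqslant j\leqslant r}a_jz^{-j-1}\Big),$$
plus a fixed function of $a_r$ when $n=r(d_i-1)$.

These equations are triangular, with diagonal blocks given by $d\mu$. So once a lift of the leading term to $E$ is chosen, they express the $a_j$ uniquely in terms of the $u_{i,n}$. In particular, some twisted Fock module contains a nonzero vector satisfying the given relations. Thus the universal module $M$ is nonzero.

The module $M$ lies in $\cC_r$ and is supported at one point of $Z$. Hence $M=\Theta(X)$, with $X=\cA'v$. By Lemma \ref{order}, $G^av=0$ for $a>0$. By \eqref{galois}, applied to $G'^av$, and \eqref{dense}, the same holds for $G'$. So $v$ lies in $F^0X$.

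Decompose $v$ into eigenvectors for $\OO(E)$, one for each point of the fiber of $E\to Z$. By triangularity, each component is an eigenvector for all the $a_j$ with $j\geqslant0$. It therefore generates a twisted Fock module, which is simple since $\kappa\neq\kappa_c$. The group $\Gamma$ permutes these nonisomorphic modules simply transitively. So $X$ is simple in $\cD^\Gamma_{\varnothing,w}$. Every submodule of $M$ is supported at the same point, and thus lies in $\cC_r(Z)$. Therefore $M$ is simple.
\end{proof}

\end{document}
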